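\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\fj}{\mathfrak j}
\newcommand{\ta}{\mathtt a}
\newcommand{\tb}{\mathtt b}
\newcommand{\tc}{\mathtt c}
\newcommand{\sM}{\mathsf M}
\newcommand{\sD}{\mathsf D}
\newcommand{\sA}{\mathsf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
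\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{{\bf Large KAM tori for quasi-linear perturbations of the defocusing NLS equation on the circle}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We prove that most finite gap tori of the defocusing NLS equation on the circle, of any size and any finite dimension, persist under small quasi-linear Hamiltonian perturbations. The perturbation is smooth, contains two derivatives of the unknown, may depend on the space variable, and is subject to no symmetry or non-degeneracy condition. The perturbed tori are ${\cal C}^\infty$-smooth and linearly stable. This confirms an expectation formulated by Kappeler and Montalto.

\medskip\noindent
{\em Keywords:} defocusing NLS equation, KAM for PDEs, quasi-linear perturbations, finite gap solutions.

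\medskip\noindent
{\em MSC 2010:} 37K55, 37K10, 35Q55

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the persistence of the finite gap solutions of the defocusing NLS (dNLS) equation
\begin{equation}\label{nls}
\ii\pa_tu=-\pa_x^2u+2|u|^2u\,,\qquad x\in\T:=\R/\Z\,,
\end{equation}
under perturbations containing as many derivatives as the equation itself. We study
\begin{equation}\label{pnls}
\ii\pa_tu=\nabla_{\bar u}H_\e(u)=-\pa_x^2u+2|u|^2u+\e\big(\pa_{\bar u}f-\pa_x\pa_{\bar w}f\big)\,,\qquad
H_\e(u):=\int_\T\big(|\pa_xu|^2+|u|^4+\e f\big)\,dx\,,
\end{equation}
where $f=f(x,u,w,\e)$ is a real valued function, smooth in the real sense, evaluated at $w=\pa_xu$. The phase spaces are the Sobolev spaces $H^s=H^s(\T,\C)$. We view them as real vector spaces, with
$$
(h,k):={\rm Re}\int_\T h\bar k\,dx\,,\qquad \Lambda(h,k):=(\ii h,k)
$$
as inner product on $L^2=H^0$ and symplectic form. We write $q=\sum_nq_ne_n$ with $e_n(x):=e^{2\pi\ii nx}$, and denote by $\ell^{1,2}_+$ the set of nonnegative sequences with $\sum_n(1+n^2)I_n<\infty$. The following theorem collects what we need about the integrability of \eqref{nls}.

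\begin{theorem}[\cite{GK}, \cite{GK1}, \cite{BKM1}]\label{thm:birk}
There is a map $\Psi:L^2\to L^2$ with $\Psi(0)=0$, $d\Psi(0)=\Id$ and the following properties.
\begin{description}
\item[{\rm (B1)}] $\Psi$ restricts to a real analytic diffeomorphism of $H^s$ for every $s\in\Z_{\ge0}$.
\item[{\rm (B2)}] $\Psi$ preserves $\Lambda$. The actions $I_n:=|q_n|^2$, $q=\Psi^{-1}(u)$, depend only on the periodic spectrum of the Zakharov--Shabat operator with potential $u$.
\item[{\rm (B3)}] On $H^1$, $H_0\circ\Psi$ is a real analytic function $H^{nls}$ of $I=(I_n)_{n\in\Z}\in\ell^{1,2}_+$.
\item[{\rm (B4)}] The frequencies $\om^{nls}_n:=\pa_{I_n}H^{nls}$ define a real analytic map $\ell^{1,2}_+\to\ell^\infty$, $I\mapsto(\om_n^{nls}-4\pi^2n^2)_n$. Near $I=0$ one has $\om_n^{nls}=4\pi^2n^2+4\sum_kI_k-2I_n+O(\|I\|^2)$.
\end{description}
\end{theorem}

Here $\Psi$ is the inverse Birkhoff map composed with the Fourier transform, cf.\ \cite[Theorem 1.1]{KM}, where the indices $n$ and $-n$ are interchanged. For (B4) see \cite[Theorem 3.2]{BKM1} and \cite{GK1}. The linear term in (B4) comes from the resonant part $2(\sum I_k)^2-\sum I_k^2$ of $\int|q|^4dx$.

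In the variable $q$, equation \eqref{nls} reads $\ii\dot q_n=\om^{nls}_n(I)q_n$. Given a finite set $S\subset\Z$, actions $\xi\in\R^S_{>0}$ and $\ph\in\T^S:=(\R/2\pi\Z)^S$, put
$$
q_\xi(\ph):=\sum_{j\in S}\sqrt{\xi_j}\,e^{-\ii\ph_j}e_j\,,\qquad U_\xi(\ph):=\Psi(q_\xi(\ph))\,,\qquad \om(\xi):=\big(\om^{nls}_j(\xi,0)\big)_{j\in S}\,.
$$
The functions $U_\xi(\ph+\om(\xi)t)$ are the $S$-gap solutions, or periodic multi-solitons, of \eqref{nls}.

The persistence of large finite gap tori under semilinear perturbations goes back to Kuksin \cite{K}, see also \cite{KP}. For the dNLS equation it was proved in \cite{GK1} under symmetry assumptions, and by Berti, Kappeler and Montalto \cite{BKM1} for general densities $f(x,u)$. Kappeler and Montalto \cite{KM} then stated the expectation that large quasi-periodic solutions survive perturbations involving $\pa_xu$, and possibly $\pa_x^2u$, and constructed canonical coordinates with tame estimates as a first step. The corresponding problem for the KdV equation was solved in \cite{BKM2}, where the dNLS case is again listed as expected (Remark (R2) there).

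To our knowledge that case has remained open, even for perturbations with one derivative. The results on quasi-linear Schr\"odinger equations \cite{FP1}, \cite{FP2}, \cite{F}, \cite{YY} concern small solutions, as do the recent constructions of infinite dimensional tori for semilinear ones \cite{BGR}, \cite{BP}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $f\in{\cal C}^\infty(\T\times\C\times\C\times[-1,1],\R)$, let $S\subset\Z$ be finite and nonempty, and let $\Xi\subset\R^S_{>0}$ be compact. Fix $s\in\Z_{\ge1}$ and $0<\varsigma<1$. Then there are compact sets $\Xi_\e\subseteq\Xi$ with
$$
\lim_{\e\to0}{\rm meas}\,(\Xi\setminus\Xi_\e)=0
$$
such that for every $\xi\in\Xi_\e$ there is a function $U\in{\cal C}^\infty(\T^S\times\T,\C)$ with the following properties.
\begin{description}
\item[{\rm (K1)}] The map $\ph\mapsto U(\ph,\cdot)$ is an embedding, the vector $\om=\om(\xi)$ is diophantine, and $u(t,x)=U(\ph+\om t,x)$ solves \eqref{pnls} for every $\ph\in\T^S$.
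\item[{\rm (K2)}] $\|U-U_\xi\|_{{\cal C}^s(\T^S\times\T)}\le|\e|^\varsigma$.
\item[{\rm (K3)}] The torus is linearly stable: every smooth solution $h$ of the linearization of \eqref{pnls} along $u$ is bounded up to a linear drift along the torus. More precisely, there is $c\in\R^S$ so that for all $n\in\Z_{\ge0}$
$$
|c|+\sup_{t\in\R}\Big\|h(t)-t\sum_{j\in S}c_j\,\pa_{\ph_j}U(\ph+\om t)\Big\|_{H^n}\le C_n\|h(0)\|_{H^n}\,,
$$
with $C_n$ independent of $h$ and $\ph$.
\end{description}
\end{theorem}

\begin{remark}
{\rm There is no restriction on $S$ or on the size of $\Xi$, and none on $f$ other than smoothness. The smoothness in $x$ is used in an essential way, whereas the semilinear result \cite{BKM1} needs only a few $x$-derivatives. We do not estimate the rate at which ${\rm meas}(\Xi\setminus\Xi_\e)$ tends to zero.}
\end{remark}

\begin{remark}
{\rm The theorem also applies to equations without a small parameter. Consider on $\R$ the Hamiltonian density $|\pa_xu|^2+|u|^4+g(u,\pa_xu)$. Give $u,\bar u$ weight one and $\pa_xu,\pa_x\bar u$ weight two, and assume that $g$ is smooth and its Taylor series at $0$ has no term of weight less than five. An example is $g=(\pa_x|u|^2)^2$. The scaling $u=\e v(\e^2t,\e x)$ leads to \eqref{pnls} for $v$, with $f=\e^{-5}g(\e v,\e^2w)$. Hence most rescaled multi-solitons of \eqref{nls} approximate, for all times, true solutions of spatial period $1/\e$.}
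\end{remark}

\noindent
{\em Outline of the proof:}
We look for $U$ by a Newton scheme and reduce the linearized operator to a normal form along the way. There are three main points.

First, we make no nonlinear change of coordinates. The linearized operator is then a differential operator, and its terms of positive order can be made constant by the changes of variables of \cite{IPT}, \cite{BBM}, \cite{FP1}, \cite{F}. Only afterwards do we remove the large term of order zero, by conjugating with $d\Psi$ along the unperturbed torus. This is the map on which the coordinates of \cite{K} and \cite{KM} are built. Since $\Psi$ commutes with translations, the matrix of $d\Psi$ decays rapidly off the diagonal. This replaces the pseudodifferential expansions used in \cite{BKM2}.

Second, the reduced operator contains a drift $m\pa_x$ with $m=O(\e)$, a term with no analogue in \cite{BKM1}. It couples the modes $j$ and $-j$ through divisors of the form $\om\cdot\ell+4\pi mj+O(1)$. For $|\ell|\ll j$ these need not move with the parameters, and in the forced problem studied in \cite{F} a non-degeneracy condition on the perturbation is imposed to bound $m$ from below. We do not try to exclude such resonances. For each $j$ at most one of them can occur, and we keep it in the normal form. It is made autonomous by a rotation of the kind used in \cite{MP}, \cite{E}.

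Third, we do not separate tangential from normal directions. The tangential modes belong to a finite block which need not be diagonalizable, and small divisors are estimated through determinants. Its kernel is compensated by a counterterm, in the spirit of \cite{M} and \cite{BB}.

\medskip\noindent
{\em Organization:}
Section \ref{sec:setup} fixes the functional setting. The conjugations by $d\Psi$ and by the regularizing map are treated in Sections \ref{sec:Q} and \ref{sec:reg}. Section \ref{sec:nf} deals with the normal form and its small divisors, and Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Appendix A contains a measure estimate for determinants.

\medskip\noindent
{\em Notation:}
We put
$$
d:=|S|\,,\qquad J:=\max\big(\{1\}\cup\{|j|:j\in S\}\big)\,,\qquad r:=(4J+2)^2\,.
$$
For $\ell\in\Z^S$, $|\ell|$ is the $\ell^1$-norm. We write $\langle\cdot\rangle$ for the average over $\T^S$, and $\tau_yh:=h(\cdot+y)$. The constants in $\lesssim$ and $O(\cdot)$ may depend on $f$, $S$, and the ball $\cO$ and number $\gamma$ fixed below. In $\lesssim_s$ they may also depend on $s$. They never depend on $\e$ or on the step of the iteration.

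\section{Hamiltonian and functional setup}\label{sec:setup}

The vector field $X_\e:=-\ii\nabla_{\bar u}H_\e$ of \eqref{pnls} satisfies $dH_\e[h]=2\Lambda(X_\e,h)$, and $d\nabla_{\bar u}H_\e(u)$ is symmetric with respect to $(\cdot,\cdot)$.

We embed $L^2$ in $L^2(\T,\C^2)$ by $h\mapsto(h,\bar h)$ and extend $\Lambda$ and all real linear operators by complex linearity, keeping their names. For $h=(h_+,h_-)$ let $h^{\rm re}:=(h_++\overline{h_-})/2\in L^2$. This operation commutes with real linear operators. A real linear operator preserving $\Lambda$ also preserves the Hermitian form
$$
\mathfrak h(h):=\|h_+\|_{L^2}^2-\|h_-\|_{L^2}^2=-2\ii\,\Lambda\big(h,(\overline{h_-},\overline{h_+})\big)\,.
$$
Matrices refer to the basis $e_{j,+}:=(e_j,0)$, $e_{j,-}:=(0,e_{-j})$. We call $p(\fj):=\sigma j$ the {\em position} of the index $\fj=(j,\sigma)$. If $D$ denotes the extension of $-\ii\pa_x^2$, then
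$$
\pa_xe_\fj=2\pi\ii\,p(\fj)\,e_\fj\,,\qquad De_\fj=4\pi^2\ii\,\sigma j^2e_\fj\,.
$$

We consider functions $h(\ph,x)$ and families $Y(\ph)$ of bounded operators on $L^2(\T,\C^2)$, both depending smoothly on a parameter $\om$ in an open set $O\subset\R^S$. For $(\ell,p)\in\Z^S\times\Z$, let $h^{(\ell,p)}$ be the Fourier coefficients of $h$, and $Y^{(\ell,p)}$ those of $(\ph,y)\mapsto\tau_yY(\ph)\tau_{-y}$. The matrix of $Y^{(\ell,p)}$ consists of the $\ell$-th Fourier coefficients of the entries $Y_{\fj\fj'}$ with $p(\fj)-p(\fj')=p$. It is a direct sum of $2\times2$ matrices, so its operator norm is comparable to the supremum of its entries. Define
$$
|Y|_s:=\sum_{|\alpha|\le r}\frac1{\alpha!}\,\sup_{\om\in O}\,\sum_{\ell,p}(1+|\ell|+|p|)^s\,\big\|\pa_\om^\alpha Y^{(\ell,p)}\big\|\,,
$$
and define $\|h\|_s$ by the same formula. For a quantity depending on $\om$ only, $|\cdot|_0$ is thus a ${\cal C}^r$-norm. By the Leibniz rule and the Neumann series,
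\begin{equation}\label{algebra}
|YY'|_s\le|Y|_s|Y'|_s\,,\qquad |YY'|_s\lesssim_s|Y|_s|Y'|_0+|Y|_0|Y'|_s\,,\qquad |Y^{-1}|_s\lesssim_s|Y|_s\quad\text{if }|Y-\Id|_0\le\tfrac12\,.
\end{equation}
The two product estimates also hold for $\|Yh\|_s$. Multiplication by a matrix function $V$ satisfies $|V|_s\lesssim\|V\|_s$. Moreover $|[\pa_{\ph_j},Y]|_s+|[\pa_x,Y]|_s\lesssim|Y|_{s+1}$, and $Y(\ph)$ is bounded on $H^s$ if $|Y|_s<\infty$.

Let $\Pi_N$ be the projection on the coefficients with $|\ell|+|p|\le N$, and $\Pi_N^\bot:=\Id-\Pi_N$. We say that $Y$ has {\em range} $N$ if $\Pi_NY=Y$. For $N\ge1$,
\begin{equation}\label{smoothing}
|\Pi_NY|_s\lesssim_sN^s|Y|_0\,,\qquad|\Pi_N^\bot Y|_s\le N^{-s'}|Y|_{s+s'}\,.
\end{equation}
The same terminology and estimates apply to functions.

\section{The Floquet map $Q$}\label{sec:Q}

In this section we draw from Theorem \ref{thm:birk} the properties of the finite gap tori which enter the proof. We denote the normal frequencies by $\Omega_j(\xi):=\om_j^{nls}(\xi,0)$, $j\notin S$.

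\begin{lemma}\label{lem:sym}
The map $\Psi$ commutes with translations and with multiplication by constants of modulus one.
\end{lemma}
\begin{proof}
Let $g_t$ be $\tau_t$ or the multiplication by $e^{2\pi\ii t}$. This is a Hamiltonian flow of period one which preserves the periodic spectrum of the Zakharov--Shabat operator. By (B2), $\tilde g_t:=\Psi^{-1}\circ g_t\circ\Psi$ is a Hamiltonian flow preserving all the actions. In particular it preserves ${\rm span}\{e_n:|n|\le N\}$, and its Hamiltonian is there a function of the actions. On the connected subset where all these $q_n$ are nonzero, it therefore acts by $q_n\mapsto e^{\ii c_n(I)t}q_n$. Periodicity gives $c_n\in2\pi\Z$, so $c_n$ is constant. Hence $\tilde g_t$ is linear on the span and equals its differential at $0$, which is $g_t$. The claim follows by density.
\end{proof}

\begin{lemma}\label{lem:nondeg}
$(i)$ The analytic function $\det\pa_\xi\om$ does not vanish identically on $\R^S_{>0}$.

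\noindent
$(ii)$ Let $\ell\in\Z^S$ and let $(c_j)_{j\notin S}$ be integers with $\sum|c_j|\le2$. If $\om\cdot\ell+\sum c_j\Omega_j$ vanishes identically on $\R^S_{>0}$, then $\ell=0$, and either $c=0$ or the sum is of the form $\Omega_j-\Omega_{-j}$.
\end{lemma}
\begin{proof}
By (B4), $\pa_{\xi_k}\om_j(0)=4-2\delta_{jk}$. This matrix has the eigenvalues $-2$ and $4d-2$, which gives $(i)$.

For $(ii)$ put $t:=\sum\ell_k+\sum c_j$. Differentiating at $\xi=0$ gives $\ell_k=2t$ for all $k\in S$, hence $\sum c_j=(1-2d)t$. If $t=0$, then $\ell=0$ and $\sum c_j=0$. Evaluating at $\xi=0$ gives $\sum c_jj^2=0$, and the claim follows.

If $t\ne0$, then $2d-1\le2$, so $S=\{k\}$. By Lemma \ref{lem:sym} the torus consists of plane waves of amplitude $\sqrt\xi$, and $\om=4\pi^2k^2+2\xi$. In the frame rotating with the wave, the linearized equation is autonomous and splits into $2\times2$ systems. Their eigenvalues give the classical Bogoliubov formula
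$$
\Omega_{k+p}=\om+8\pi^2kp+2\pi|p|\sqrt{4\pi^2p^2+4\xi}\,.
$$
Thus $\om\ell+\sum c_j\Omega_j=2t\xi+O(\sqrt\xi)$ as $\xi\to\infty$, a contradiction.
\end{proof}

From now on we fix an open ball $\cO\subset\R^S$ such that $\xi\mapsto\om(\xi)$ has an analytic inverse branch $\xi(\om)\in\R^S_{>0}$ near $\overline\cO$. We use $\om\in\cO$ as parameter and write $U_0:=U_{\xi(\om)}$. By (B1), $U_0$ is smooth in $(\ph,x,\om)$. The matrix
$$
\mathsf T_{jk}:=2\sqrt{\xi_j\xi_k}\;\pa_{\xi_k}\om_j\,,\qquad j,k\in S\,,
$$
is invertible on $\overline\cO$. Define real linear operators $Q(\ph)$ and $Z_0$ on $L^2$ by
\begin{align*}
Q(\ph)h&:=d\Psi(q_\xi(\ph))\Big[\sum_{j\in S}e^{-\ii\ph_j}h_je_j+\sum_{j\notin S}h_je_j\Big]\,,\\
(D+Z_0)h&:=\ii\sum_{j,k\in S}\mathsf T_{jk}({\rm Re}\,h_k)\,e_j+\ii\sum_{j\notin S}\Omega_jh_je_j\,.
\end{align*}

\begin{proposition}\label{prop:Q}
The operators $Q(\ph)$ preserve $\Lambda$, the operator $Z_0$ has range $2J$, and $|Q^{\pm1}|_s+|Z_0|_s\lesssim_s1$ on $\cO$ for all $s$. Furthermore
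\begin{equation}\label{floquet}
\big(\om\cdot\pa_\ph-dX_0(U_0)\big)\,Q=Q\,\big(\om\cdot\pa_\ph+D+Z_0\big)\,.
\end{equation}
\end{proposition}
\begin{proof}
The first claim follows from (B2), and the claims on $Z_0$ from its definition and (B4). By Lemma \ref{lem:sym},
$$
\tau_y\,d\Psi(q_\xi(\ph))\,\tau_{-y}=d\Psi(\tau_yq_\xi(\ph))=d\Psi\big(q_\xi((\ph_j-2\pi jy)_{j\in S})\big)\,.
$$
Since $\Psi$ is an analytic diffeomorphism of $L^2$, the operator $\tau_yQ(\ph)\tau_{-y}$ and its inverse are smooth functions of $(\ph,y,\om)$ in the operator norm. Their Fourier coefficients therefore decay faster than any power, which bounds $|Q^{\pm1}|_s$.

Finally, $d\Psi$ conjugates the linearization of \eqref{nls} along $U_0(\ph+\om t)$ to that of $\ii\dot q_n=\om^{nls}_n(I)q_n$ along $q_\xi(\ph+\om t)$. In the variables $h_j$, the variation of $I_k$ is $2\sqrt{\xi_k}\,{\rm Re}\,h_k$ for $k\in S$ and zero otherwise. So the latter linearization reads $\dot h=-(D+Z_0)h$, which is \eqref{floquet}.
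\end{proof}

\section{The regularizing map}\label{sec:reg}

We introduce a counterterm $\zeta\in\R^S$ and look for zeros of
$$
F(U,\zeta):=\om\cdot\pa_\ph U-X_\e(U)+\zeta\cdot E\,,\qquad \zeta\cdot E:=\sum_{j\in S}\zeta_jE_j\,,\qquad E_j:=Qe_j\,.
$$

\begin{lemma}\label{lem:zeta}
If $F(U,\zeta)=0$ and $U$ is sufficiently close to $U_0$ in ${\cal C}^1$, then $\zeta=0$.
\end{lemma}
\begin{proof}
Integrating by parts, we see that $\langle\Lambda(\pa_{\ph_j}U,\pa_{\ph_k}U)\rangle$ is symmetric in $j,k$. It is also antisymmetric, so it vanishes. Furthermore $\Lambda(X_\e(U),\pa_{\ph_k}U)=\frac12\pa_{\ph_k}H_\e(U)$ has zero average. Hence $\sum_j\zeta_j\langle\Lambda(E_j,\pa_{\ph_k}U)\rangle=0$ for all $k\in S$. Since $\pa_{\ph_k}U_0=Q(-\ii\sqrt{\xi_k}e_k)$, the matrix of this system is close to the invertible matrix $(-\sqrt{\xi_k}\,\delta_{jk})$.
\end{proof}

Fix $0<\gamma<1$. In this section we conjugate the linearized operator $L:=\om\cdot\pa_\ph-dX_\e(U)$ to a small bounded perturbation of an operator with constant coefficients.

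\begin{proposition}\label{prop:reg}
There are $\mu\in\Z_{\ge1}$ and $\delta_*>0$ such that the following holds on $\cO$, and on any open subset of it. To $|\e|\le\delta_*$ and $U$ with $\|U-U_0\|_\mu\le\delta_*$ one can associate real numbers $\lambda,m$, a family of operators $R=R(U)$, and linear operators $\cV,\cW,\cE$ on functions of $(\ph,x)$, with $\cV,\cW$ invertible, so that
\begin{equation}\label{conj}
L\,\cV=\cW\,\big(\cD+D+Z_0+R\big)+\cE\,,\qquad\cD:=\lambda\,\om\cdot\pa_\ph+m\pa_x\,.
\end{equation}
\begin{description}
\item[{\rm (R1)}] For $(\e,U)=(0,U_0)$ one has $\lambda=1$, $m=0$, $R=0$. In general $|R|_s\lesssim_s1+\|U\|_{s+\mu}$, and for two pairs $(\e,U)$, $(\e',U')$,
$$
|\lambda-\lambda'|_0+|m-m'|_0+|R-R'|_0\lesssim|\e-\e'|+\|U-U'\|_\mu\,.
$$
\item[{\rm (R2)}] $\|\cV h\|_s+\|\cW^{\pm1}h\|_s+\|Lh\|_s\lesssim_s\|h\|_{s+\mu}+\|U\|_{s+\mu}\|h\|_\mu$, and $\|\cW^{-1}E_j-e_j\|_0\lesssim|\e|$.
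\item[{\rm (R3)}] On an open set where $|\om\cdot\ell|\ge\gamma|\ell|^{-d}$ for $0<|\ell|\le K$, one has
$$
\|\cE h\|_0\lesssim_sK^{-s}(1+\|U\|_{s+\mu})\|h\|_\mu\qquad\forall s\,.
$$
At any $\om$ satisfying this condition for all $\ell\ne0$, one has $\cE=0$.
\item[{\rm (R4)}] $(\cV h)(\ph)=\cC_1(\ph)\,(\cC_2Qh)(\ph+\om\vartheta(\ph))$, where $\vartheta$ is a smooth real function and $\ph\mapsto\ph+\om\vartheta(\ph)$ is a diffeomorphism close to the identity. The operators $\cC_1(\ph),\cC_2(\ph)$ preserve $\Lambda$, and they and their inverses are bounded on each $H^n$, uniformly in $\ph$.
\item[{\rm (R5)}] $\|F(U,\zeta)\|_s\lesssim_s1+|\zeta|_0+\|U\|_{s+\mu}$, and $\|F(U+h,\zeta)-F(U,\zeta)-Lh\|_0\lesssim\|h\|_\mu^2$ if $\|h\|_\mu\le\delta_*$.
\end{description}
\end{proposition}

\begin{proof}
Let $\chi$ be a smooth even function which equals $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$. Put $\chi_\ell:=\chi(\gamma^{-1}|\ell|^d\om\cdot\ell)$. Let $\mathcal I$ and $\cP$ be the Fourier multipliers on $\T^S$ with symbols $\chi_\ell/(\ii\,\om\cdot\ell)$ and $1-\chi_\ell$ for $\ell\ne0$, and $0$ for $\ell=0$. Then
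$$
\om\cdot\pa_\ph\,\mathcal Ig=g-\langle g\rangle-\cP g\,.
$$
Below, $\pa_x^{-1}$ is the primitive with zero mean, the $c_i$ are real scalar functions of $(\ph,x)$, and the $V_i$ are real $2\times2$ matrix functions acting on $\C=\R^2$.

\smallskip\noindent
{\em Step 1: a scalar principal part.}
We have $L=\om\cdot\pa_\ph+\ii\mathcal A$, where $\mathcal A=d\nabla_{\bar u}H_\e(U)$ is a symmetric differential operator. Its principal part is $-a_0\pa_x^2$, with $a_0=\Id+\frac\e2\pa_w^2f$ symmetric and positive. Put
$$
a_1:=\sqrt{\det a_0}\,,\qquad\mathcal M:=(a_0/a_1)^{-1/2}\,.
$$
The matrix $\mathcal M$ is symmetric with determinant one, so $\mathcal M^{-1}\ii=\ii\mathcal M$. The operator $\mathcal M\mathcal A\mathcal M+\pa_xa_1\pa_x$ is symmetric and of order at most one. Its first order coefficient is therefore an antisymmetric matrix, that is, a real multiple of $\ii$. Thus
$$
L_1:=\mathcal M^{-1}L\mathcal M=\om\cdot\pa_\ph-\ii\,\pa_xa_1\pa_x+c_1\pa_x+V_1\,.
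$$

\noindent
{\em Step 2: a change of the space variable.}
Put
$$
a_2(\ph):=\Big(\int_\T a_1^{-1/2}dx\Big)^{-2}\,,\quad\beta:=\pa_x^{-1}\big(\sqrt{a_2/a_1}-1\big)\,,\quad(\mathcal Bh)(\ph,x):=\sqrt{1+\pa_x\beta}\;h(\ph,x+\beta)\,.
$$
For each $\ph$, $\mathcal B$ is unitary. So $\mathcal B^{-1}\pa_xa_1\pa_x\mathcal B$ is a symmetric scalar operator with real coefficients. Its leading coefficient is $a_1(1+\pa_x\beta)^2=a_2(\ph)$, so it has no first order term. Hence
$$
L_2:=\mathcal B^{-1}L_1\mathcal B=\om\cdot\pa_\ph+a_2D+c_2\pa_x+V_2\,.
$$

\noindent
{\em Step 3: a change of time.}
Put $\lambda:=1/\langle a_2\rangle$, $\vartheta:=\lambda\,\mathcal Ia_2$, $\tilde a:=a_2-\cP a_2$, and $(\mathcal Th)(\ph):=h(\ph+\om\vartheta(\ph))$. Then $1+\om\cdot\pa_\ph\vartheta=\lambda\tilde a$, and therefore
$$
\big(L_2-(\cP a_2)D\big)\mathcal T=\tilde a\,\mathcal TL_3\,,\qquad L_3=\lambda\,\om\cdot\pa_\ph+D+c_3\pa_x+V_3\,.
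$$

\noindent
{\em Step 4: the first order term.}
Put $\bar c(\ph):=\int_\T c_3\,dx$, $m:=\langle\bar c\rangle$, $\eta:=-\lambda^{-1}\mathcal I\bar c$, and $(\mathcal Sh)(\ph,x):=h(\ph,x+\eta(\ph))$. Then
$$
\mathcal S^{-1}\big(L_3-(\cP\bar c)\pa_x\big)\mathcal S=\lambda\,\om\cdot\pa_\ph+D+c_4\pa_x+V_4\,,\qquad c_4=\mathcal S^{-1}c_3-\bar c+m\,.
$$
The mean of $c_4$ in $x$ equals $m$. Conjugation by $e^{\ii\psi}$ adds $2\pa_x\psi$ to $c_4$. With $\psi:=\frac12\pa_x^{-1}(m-c_4)$ we thus arrive at an operator $\cD+D+V$, where $V$ is a matrix function.

\smallskip\noindent
{\em Step 5: the term of order zero.}
Write $-dX_0(U_0)=D+V_0$. By \eqref{floquet}, $Q^{-1}(\cD+D+V)Q=\cD+D+Z_0+R$, where
$$
R:=Q^{-1}\Big((\lambda-1)(\om\cdot\pa_\ph Q)+m[\pa_x,Q]+(V-V_0)Q\Big)\,.
$$
With $\cC_1:=\mathcal M\mathcal B$ and $\cC_2:=\mathcal Se^{\ii\psi}$ we obtain \eqref{conj} and (R4) for
$$
\cV:=\cC_1\mathcal T\cC_2Q\,,\qquad\cW:=\tilde a\,\cV\,,\qquad\cE:=\cC_1\Big((\cP a_2)D\,\mathcal T+\tilde a\,\mathcal T(\cP\bar c)\pa_x\Big)\cC_2Q\,.
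$$
If $\e=0$, all the maps in Steps 1--4 are the identity, for any $U$. In that case $\lambda=1$, $m=0$, $\cW=Q$, and $D+V=-dX_0(U)$.

\smallskip\noindent
{\em Step 6: estimates.}
We use the calculus of smooth tame maps in \cite[Part II, Sections 2.1--2.3]{H}. On a compact manifold, nonlinear differential operators, the composition of a function with a diffeomorphism, and the inversion of diffeomorphisms are smooth tame maps. Compositions of smooth tame maps are smooth tame. Near any point, each derivative of such a map is bounded in the $s$-norm by $C_s(1+\|\cdot\|_{s+\mu})$, with $\mu$ and the neighbourhood independent of $s$. For arguments in which the map is linear, the bound takes the form displayed in (R2).

The averages, $\pa_x^{-1}$, and the maps $(\om,g)\mapsto\mathcal Ig,\ \cP g$ are smooth tame as well, since each $\om$-derivative of the symbols grows polynomially in $\ell$. Hence $F$ and all the objects in Steps 1--4 are smooth tame maps of $(\om,\e,U)$ and of the function they act on. The set $\{(\om,0,U_0):\om\in\overline\cO\}$ is compact. So one $\mu$ and one neighbourhood of this set serve for all their derivatives of order at most $r+2$. By the chain rule the bounds then hold in our norms, which contain $r$ derivatives in $\om$. Together with the mean value theorem and Proposition \ref{prop:Q}, this gives (R1), (R2) and (R5).

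Finally, $\cE h$ is bilinear in $(\cP a_2,\cP\bar c)$ and $h$. On the set considered in (R3), $\cP$ annihilates the harmonics $|\ell|\le K$. So (R3) follows from \eqref{smoothing}, after increasing $\mu$.
\end{proof}

\section{The normal form and its small divisors}\label{sec:nf}

In this section $K$ is a large number, and we study operators
\begin{equation}\label{data}
\cN=\lambda\,\om\cdot\pa_\ph+m\pa_x+D+Z\,,\qquad|\lambda-1|_0+|m|_0+|Z-Z_0|_0\le\nu\quad\text{on }\cO\,,
\end{equation}
with $\lambda,m$ real and $\nu$ small. The constants $\kappa\in(0,\frac12)$ and $L_0\ge2J^2$ below are fixed in the proof of Lemma \ref{lem:measure}. They depend only on $S$ and $\cO$. We assume $K>L_0$.

\medskip\noindent
{\bf Blocks and shifts:}
We partition the indices into {\em $K$-blocks} of three kinds:
\begin{itemize}
\item the {\em low block} $B_0:=\{(j,\sigma):|j|\le J\}$,
\item the {\em pairs} $\{(j,\sigma),(-j,\sigma)\}$ with $J<j\le K$,
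\item the {\em singletons} $\{(j,\sigma)\}$ with $|j|>K$.
\end{itemize}
Let $j_B$ be the largest value of $|j|$ in the block $B$. Each pair $B$ with $j_B>L_0$ is given a {\em shift} $\ell_B\in\Z^S$ with $|\ell_B|\le\kappa j_B$. For all other blocks $\ell_B:=0$. We put $\ell_\fj:=\ell_B$ if $\fj=(-j_B,\sigma)$ belongs to a pair $B$, and $\ell_\fj:=0$ otherwise. Define
$$
\Gamma(\ph)e_\fj:=e^{\ii\ell_\fj\cdot\ph}e_\fj\,.
$$
We say that $Z$ is in {\em normal form} if $\Gamma^{-1}Z\Gamma$ is independent of $\ph$ and leaves the span of every block invariant. In that case
\begin{equation}\label{blocks}
\Gamma^{-1}\cN\,\Gamma=\lambda\,\om\cdot\pa_\ph+\bigoplus_BA_B\,,\qquad
A_B:=\Big({\rm diag}(\ii\lambda\,\om\cdot\ell_\fj)+m\pa_x+D+\langle\Gamma^{-1}Z\Gamma\rangle\Big)_{BB}\,.
\end{equation}
The last formula defines $A_B$ on all of $\cO$ for any choice of the shifts, whether or not $Z$ is in normal form.

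To treat the first and second Melnikov conditions together, we add a fictitious one dimensional block $*$. It has position $0$, and $j_*$, $\ell_*$, $A_*$ and the restriction of $D$ to it are zero. For a block $B$, a block or fictitious block $B'$, and $\ell\in\Z^S$, we consider the linear map on matrices
$$
\sM=\sM(\ell,B,B'):\ Y\mapsto\ii\lambda\,\om\cdot\ell\;Y+A_BY-YA_{B'}\,.
$$
It acts on a space of dimension at most $r$, which we endow with the Hilbert--Schmidt norm. The triple $(\ell,B,B')$ is called {\em admissible} if
\begin{itemize}
\item $|\ell|\le2K$,
\item $B$ and $B'$ contain indices whose positions differ by at most $K$,
\item it is neither of the form $(0,B,B)$ nor equal to $(0,B_0,*)$.
\end{itemize}
In particular, two singletons $\{(j,\sigma)\}$, $\{(-j,\sigma)\}$ never occur together in an admissible triple. For admissible triples all the positions involved differ by at most $3K$. Since $D$ does not depend on $\om$, it follows that
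\begin{equation}\label{dM}
\|\pa_\om^\alpha\sM\|\lesssim K\,,\qquad1\le|\alpha|\le r\,.
\end{equation}
Finally, let $B$ be a pair with $j_B>L_0$. Put $\rho_B:=j_B$ if $\ell_B\ne0$, and $\rho_B:=\kappa j_B$ if $\ell_B=0$. We call the triples $(\ell,B,B)$ with $0<|\ell|\le\rho_B$ {\em exceptional}.

\medskip\noindent
{\bf The initial set of parameters:}
Let $L_1:=8\pi^2L_0^2$. We denote by $G_0$ the compact set of all $\om\in\cO$ with ${\rm dist}(\om,\pa\cO)\ge\gamma$ such that
\begin{equation}\label{G0}
|\om\cdot\ell|\ge2\gamma|\ell|^{-d}\quad\forall\,\ell\ne0\,,\qquad\Big|\om\cdot\ell+\sum c_j\Omega_j\Big|\ge\gamma\,.
\end{equation}
The second condition is imposed for the finitely many combinations in Lemma \ref{lem:nondeg}$(ii)$ with $|\ell|\le L_1$ and $|j|\le L_0$, except the two kinds with $\ell=0$ listed there. By that lemma,
\begin{equation}\label{measG0}
{\rm meas}(\cO\setminus G_0)\to0\qquad\text{as }\gamma\to0\,.
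\end{equation}
We put $\tau:=r(3d+3)+1$. The next three lemmas hold for $\nu$ small and $K$ large, depending only on $S$, $\cO$ and $\gamma$.

\begin{lemma}\label{lem:measure}
There is an open set $\mathcal R\subset\cO$ with ${\rm meas}\,\mathcal R\lesssim K^{-1}$ such that $\|\sM^{-1}\|\le K^\tau$ on $G_0\setminus\mathcal R$, for every choice of the shifts and every admissible triple which is not exceptional.
\end{lemma}
\begin{proof}
Write $\sM=\ii\,\om\cdot\ell+\sD+\sA$, where $\sD Y:=D_{BB}Y-YD_{B'B'}$ is diagonal and independent of $\om$. By \eqref{data},
\begin{equation}\label{Abound}
\|\sA\|_{{\cal C}^r(\cO)}\le C_1\Big(1+|\ell_B|+|\ell_{B'}|+\nu\big(|\ell|+j_B+j_{B'}\big)\Big)\,,
\end{equation}
with $C_1$ depending only on $S$ and $\cO$. Let $\Theta:=1+\sup_\cO|\om|$, and let $\theta$ be the constant of Lemma \ref{lem:det} for $C_2=16\Theta$. Call a triple, with given shifts, {\em transversal} if
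$$
\ell\ne0\,,\qquad\|\sD\|\le16\Theta|\ell|\,,\qquad\|\sA\|_{{\cal C}^r(\cO)}\le\theta|\ell|\,.
$$
We distinguish four cases. The inequalities in them hold if we choose first $\kappa$ small, then $L_0$ large, and finally $\nu$ small.

\smallskip\noindent
{\em Case 1: $B=B'$ is a singleton.} Then $\sM=\ii\lambda\,\om\cdot\ell$ with $\ell\ne0$, so $\|\sM^{-1}\|\lesssim K^d$ on $G_0$.

\smallskip\noindent
{\em Case 2: $j_B,j_{B'}\le L_0$.} There are no shifts. If $|\ell|>L_1$, then $\|\sD\|\le|\ell|$ and $\|\sA\|_{{\cal C}^r}\le C_1(L_1^{-1}+3\nu)|\ell|$, so the triple is transversal.

There remain finitely many triples with $|\ell|\le L_1$. For $(\lambda,m,Z)=(1,0,Z_0)$, the eigenvalues of $A_B$ are $\ii\sigma\Omega_j$ for $(j,\sigma)\in B$, $j\notin S$, together with $0$ if $B=B_0$. So the eigenvalues of $\sM$ are $\ii$ times combinations as in Lemma \ref{lem:nondeg}$(ii)$. The two kinds listed there could only arise from $(0,B,B)$ or $(0,B_0,*)$, which are not admissible. By \eqref{G0} and compactness, $\|\sM^{-1}\|\lesssim1$ on $G_0$. This persists for small $\nu$.

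\smallskip\noindent
{\em Case 3: $B\ne B'$ and $\max(j_B,j_{B'})>L_0$.} Let $\Delta$ be the smallest modulus of an eigenvalue of $\sD$. These eigenvalues are $4\pi^2\ii(\sigma j^2-\sigma'j'^2)$ with $(|j|,\sigma)\ne(|j'|,\sigma')$. Therefore
$$
\Delta\ge4\pi^2(j_B+j_{B'})>L_0\,,\qquad\|\sD\|\le\Delta+8\pi^2J^2\le2\Delta\,.
$$
If $|\ell|\le\Delta/(8\Theta)$, then $|\om\cdot\ell|\le\Delta/8$ and $\|\sA\|\le C_1(L_0^{-1}+\kappa+2\nu)\Delta\le\Delta/4$. Hence $\|\sM^{-1}\|\le1$. Otherwise $\Delta<8\Theta|\ell|$, and \eqref{Abound} gives $\|\sA\|_{{\cal C}^r}\le9\Theta C_1(L_0^{-1}+\kappa+\nu)|\ell|$. So the triple is transversal.

\smallskip\noindent
{\em Case 4: $B=B'$ is a pair, $j_B>L_0$ and $|\ell|>\rho_B$.} Here $\sD=0$. By the definition of $\rho_B$ we have $|\ell_B|\le\kappa|\ell|$ and $\kappa L_0<\kappa j_B<|\ell|$. Thus
$$
\|\sA\|_{{\cal C}^r}\le C_1\big((\kappa L_0)^{-1}+2\kappa+3\nu/\kappa\big)|\ell|\,,
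$$
and the triple is transversal.

\smallskip
The transversal triples found in Cases 2--4 satisfy $|\ell|+j_B+j_{B'}\lesssim K$. Counted with all possible shifts $\ell_B,\ell_{B'}$, their number is $O(K^{3d+2})$. We apply Lemma \ref{lem:det} to each of them with $\eta=K^{-r(3d+3)}$, and let $\mathcal R$ be the union of the sets it excludes.
\end{proof}

The exceptional triples are handled by the choice of the shifts, without removing any parameter.

\begin{lemma}\label{lem:shift}
Let $B$ be a pair with $j_B>L_0$, and assume that $Z_{BB}$ is diagonal and independent of $\ph$. For any cube $\mathcal Q\subset\R^S$ of side $K^{-\tau}$ there is a shift $\ell_B$ such that
$$
\|\sM(\ell,B,B)^{-1}\|\le2K^{d+1}\qquad\text{for }\ \om\in\mathcal Q\cap G_0\,,\quad0<|\ell|\le\rho_B\,.
$$
\end{lemma}
\begin{proof}
Let $\mathsf a_\pm$ be the diagonal entries of $m\pa_x+D+Z$ at $(\pm j_B,\sigma)$, and put $\varpi_\ell:=\mathsf a_+-\mathsf a_--\ii\lambda\,\om\cdot\ell$. The map $\sM(\ell,B,B)$ is diagonal, with entries
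$$
\ii\lambda\,\om\cdot\ell\,,\qquad\ii\lambda\,\om\cdot\ell\pm\varpi_{\ell_B}\,.
$$
For $|\ell|\le K$, the function $\varpi_\ell$ varies by $O(K^{1-\tau})$ on $\mathcal Q\cap\cO$. For $0<|\ell|\le K$, we have $|\lambda\,\om\cdot\ell|\ge\gamma K^{-d}$ on $G_0$. Fix a point $\om_*\in\mathcal Q\cap G_0$.

Suppose that $|\varpi_{\ell'}(\om_*)|\le K^{-d-1}$ for some $|\ell'|\le\kappa j_B$. Then we take $\ell_B:=\ell'$. For $0<|\ell|\le j_B$, all the entries have modulus at least $\gamma K^{-d}-2K^{-d-1}\ge K^{-d-1}$.

If there is no such $\ell'$, we take $\ell_B:=0$. The entries are then $\ii\lambda\,\om\cdot\ell$, $\varpi_{-\ell}$ and $-\varpi_\ell$. For $0<|\ell|\le\kappa j_B$ they have modulus at least $K^{-d-1}/2$.
\end{proof}

We can now solve the two linear equations needed in the iteration.

\begin{lemma}\label{lem:solve}
Let $O\subset\cO$ be an open set within distance $K^{-1}$ of $G_0$. Assume that on $O$ the shifts are locally constant, $Z$ is in normal form, and $\|\sM^{-1}\|\le2K^\tau$ for all admissible triples. Then the following holds on $O$, with an exponent $C$ depending only on $S$.

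\noindent
$(i)$ For any $R$ of range $K$, there are $Y$ of range $6K$ and $Z'$ of range $K$, with $Z'$ in normal form, such that
$$
[\cN,Y]=Z'-R\,,\qquad|Y|_1+|[D,Y]|_0+|Z'|_0\le K^C|R|_0\,.
$$
$(ii)$ Let $g$ and $\tilde E_j$, $j\in S$, have range $K$, with $\|\tilde E_j-e_j\|_0\le\nu$. Then there are $k$ of range $3K$ and $\hat\zeta\in\C^S$ such that
$$
\cN k+\hat\zeta\cdot\tilde E=g\,,\qquad\|k\|_0+|\hat\zeta|_0\le K^C\|g\|_0\,.
$$
\end{lemma}
\begin{proof}
By \eqref{dM}, the ${\cal C}^r(O)$-norms of the inverses $\sM^{-1}$ are bounded by a fixed power of $K$.

$(i)$ Conjugation by $\Gamma$ only relabels Fourier coefficients, and changes $\ell$ by at most $2\kappa K\le K$. Let $\tilde R_{BB'}(\ell)$ be the Fourier coefficients of the blocks of $\Gamma^{-1}R\Gamma$. Let $Z'$ be the part of $R$ corresponding to the triples $(0,B,B)$. Every other triple with $\tilde R_{BB'}(\ell)\ne0$ is admissible, and for these we put
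$$
\tilde Y_{BB'}(\ell):=-\sM(\ell,B,B')^{-1}\tilde R_{BB'}(\ell)\,.
$$
All other coefficients of $\tilde Y$ are set to zero. By \eqref{blocks}, $Y:=\Gamma\tilde Y\Gamma^{-1}$ solves the equation. Its nonzero coefficients have $|\ell|\le3K$ and $|p|\le3K$. There are $O(K^{d+1})$ such $(\ell,p)$, so the bound on the entries gives the bounds on $|Y|_1$ and $|Z'|_0$. The bound on the commutator follows from
$$
[D,Y]=Z'-R-[\lambda\,\om\cdot\pa_\ph+m\pa_x+Z,\,Y]\,.
$$

$(ii)$ We first solve for the average over $\ph$ of the low block component:
$$
A_{B_0}k_0+\hat\zeta\cdot\langle\tilde E\rangle_{B_0}=\langle g\rangle_{B_0}\,.
$$
We look for $k_0$ whose components with $j\in S$ lie in the span of the vectors $e_j=e_{j,+}+e_{j,-}$. This gives a square linear system for $(k_0,\hat\zeta)$. For the unperturbed data it maps $k_0=e_k$, $k\in S$, to $\sum_j\mathsf T_{jk}(\ii e_j)$, it maps $\hat\zeta$ to $\sum_j\hat\zeta_je_j$, and it multiplies the remaining $e_{j,\sigma}$ by $\ii\sigma\Omega_j$. Since $\mathsf T$ is invertible and $|\Omega_j|\ge\gamma/2$ on $O$, its inverse is bounded in ${\cal C}^r(O)$. This persists for small $\nu$.

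Every other nonzero component of $\Gamma^{-1}(g-\hat\zeta\cdot\tilde E)$ corresponds to an admissible triple $(\ell,B,*)$. Applying $\sM(\ell,B,*)^{-1}$ to it gives the corresponding component of $\Gamma^{-1}k$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first set up an iteration in which each Newton step is accompanied by one step of reduction to normal form. We then pass to the limit and prove linear stability.

\subsection{The iteration}\label{sec:iter}

We may assume $\e\ne0$. Given a large exponent $\ta$, put
$$
N_0:=|\e|^{-1/(2\ta+1)}\,,\qquad N_{n+1}:=N_n^{4/3}\,,\qquad K_n:=N_n^{7/6}\,,\qquad\delta_n:=K_n^{-\tau-2}\,,\qquad K_{-1}:=L_0\,.
$$
We construct compact sets $G_0\supseteq G_1\supseteq\dots$, and $U_n,\zeta_n,\Phi_n,Z_n$ defined on all of $\cO$, starting from $U_0$, $\zeta_0=0$, $\Phi_0=\Id$ and $Z_0$. Let $O_0:=\cO$, and let $O_n$ be the open $\delta_{n-1}$-neighbourhood of $G_n$. Let $\cD_n,\cV_n,\cW_n,\cE_n$ be associated to $U_n$ by Proposition \ref{prop:reg}, and put $\cN_n:=\cD_n+D+Z_n$. The errors at step $n$ are $F_n:=F(U_n,\zeta_n)$ and
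\begin{align}
R_n&:=\Phi_n^{-1}\big(\cD_n+D+Z_0+R(U_n)\big)\Phi_n-\cN_n\nonumber\\
&\phantom{:}=\Phi_n^{-1}\Big([\cD_n+D,\Phi_n]+(Z_0+R(U_n))\Phi_n\Big)-Z_n\,.\label{Rn}
\end{align}
We measure them by $\epsilon_n:=\max\big(\|F_n\|_0^{1/2},|R_n|_0\big)$, the norms being taken on $O_n$. We also use the submultiplicative norm $[\![Y]\!]:=|Y|_1+|[D,Y]|_0$.

\begin{proposition}\label{prop:iter}
There is an exponent $\tb$ such that, for any $\ta\ge10\tb+2d+4$ and all sufficiently small $\e$, the sequences can be constructed so that the following holds for all $n\ge0$.
\begin{description}
\item[{\rm (S1)}] $U_n-U_0$, $\Phi_n$ and $Z_n$ have range $N_n$.
\item[{\rm (S2)}] On $O_n$, the $K_{n-1}$-blocks carry locally constant shifts for which $Z_n$ is in normal form. A shift is never changed once it is chosen. On all of $\cO$, the part of $Z_n$ involving indices with $|j|>K_{n-1}$ is diagonal and independent of $\ph$.
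\item[{\rm (S3)}] $\epsilon_n\le N_n^{-\ta}$, and ${\rm meas}(G_n\setminus G_{n+1})\lesssim K_n^{-1}$.
\item[{\rm (S4)}] Suppose that $\epsilon_n\le N_n^{-\tc}$, where either $\tc=\ta$, or $\tc>\ta$ and $n$ is large enough depending on $\tc$. Then $\epsilon_{n+1}\le N_{n+1}^{-21\tc/20}$. Moreover $\Phi_{n+1}=\Phi_n(\Id+Y_n)$, and on $\cO$
\begin{gather*}
\|U_{n+1}-U_n\|_\mu+|\zeta_{n+1}-\zeta_n|_0\le N_n^{\tb-2\tc}\,,\qquad[\![Y_n]\!]+|Z_{n+1}-Z_n|_0\le N_n^{\tb-\tc}\,,\\
\|U_{n+1}-U_n\|_s\lesssim_sK_n^sN_n^{\tb-2\tc}\qquad\forall s\,.
\end{gather*}
\end{description}
\end{proposition}

\begin{proof}
For $n=0$, (S1) and (S2) hold with all shifts zero. By (R1), $\epsilon_0\lesssim|\e|^{1/2}$, so $\epsilon_0\le N_0^{-\ta}$ for small $\e$.

Assume that the construction has reached step $n$, and write $N=N_n$, $K=K_n$. Summing (S4) with $\tc=\ta$ over the previous steps, we get on $\cO$
\begin{equation}\label{apriori}
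\|U_n-U_0\|_\mu+|\zeta_n|_0+[\![\Phi_n-\Id]\!]+|Z_n-Z_0|_0\lesssim N_0^{-2}\,.
\end{equation}
So Proposition \ref{prop:reg} applies to $U_n$, and by (R1), $\cN_n$ satisfies \eqref{data} with $\nu=N_0^{-1}$.

\smallskip\noindent
{\em Selection of the parameters.}
Tile $\R^S$ by cubes of side $K^{-\tau}$. We obtain $G_{n+1}$ by removing from $G_n$ the set $\mathcal R$ of Lemma \ref{lem:measure} for $\cN_n$, and the open $4\delta_n$-neighbourhood of the faces of the cubes. The removed set has measure $O(K^{-1})$.

On each cube we give the new pairs, those with $K_{n-1}<j_B\le K$, the shifts of Lemma \ref{lem:shift}. This is possible by (S2). Let $O'\subset O_n$ be the open $3\delta_n$-neighbourhood of $G_{n+1}$. On $O'$ all the shifts are locally constant, and $Z_n$ is in normal form for the $K$-blocks.

We claim that
\begin{equation}\label{melnikov}
\|\sM^{-1}\|\le K^\tau\quad\text{on }G_{n+1}\text{, for all admissible triples.}
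\end{equation}
By Lemma \ref{lem:measure}, only the exceptional triples $(\ell,B,B)$ have to be considered. Let $i\le n$ be the step at which $B$ received its shift. For $\cN_i$, Lemma \ref{lem:shift} gave the bound $2K_i^{d+1}$. By (S4) and (R1), the map $\sM(\ell,B,B)$ has changed since then by $O(K_iN_i^{\tb-\ta})$. As $\ta\ge\tb+2d+4$, this is less than $\frac14K_i^{-d-1}$. Hence its inverse is still bounded by $4K_i^{d+1}\le K^\tau$, which proves \eqref{melnikov}.

By \eqref{dM} and the choice of $\delta_n$, we have $\|\sM^{-1}\|\le2K^\tau$ on $O'$. Similarly, $|\om\cdot\ell|\ge\gamma|\ell|^{-d}$ on $O'$ for $0<|\ell|\le K$. Thus Lemma \ref{lem:solve} and (R3) are available on $O'$.

\smallskip\noindent
{\em High norms.}
In the rest of the proof, $C$ denotes exponents independent of $\ta,\tc,n,\e$. We write $O(N^{-\infty})$ for a quantity which is $\lesssim_sN^{-s}$ for every $s$. Put
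$$
g:=-\Phi_n^{-1}\cW_n^{-1}F_n\,,\qquad\tilde E_j:=\Phi_n^{-1}\cW_n^{-1}E_j\,.
$$
By (R2) and \eqref{apriori}, $\|\tilde E_j-e_j\|_0\le\nu$. By (S1), \eqref{apriori}, \eqref{algebra} and \eqref{smoothing},
$$
\|U_n\|_s+|\Phi_n^{\pm1}|_s+|[D,\Phi_n]|_s+|Z_n|_s\lesssim_sN^s\,.
$$
Then \eqref{Rn}, (R1), (R2) and (R5) give
$$
\|F_n\|_s+|R_n|_s+\|g\|_s+\|\tilde E_j\|_s\lesssim_sN^{s+C}\,.
$$
Since $K=N^{7/6}$, the projections $\Pi_K^\bot$ of these four objects are $O(N^{-\infty})$ in every norm.

Now let $\epsilon_n\le N^{-\tc}$, and let $N$ be so large that the $O(N^{-\infty})$ terms occurring here and below are smaller than $N^{-10\tc}$. For $\tc=\ta$ this is achieved by taking $\e$ small. Splitting at $K$, we obtain on $O_n$
\begin{equation}\label{low}
\|F_n\|_\mu+\|g\|_0\le N^{C-2\tc}\,,\qquad|R_n|_\mu\le N^{C-\tc}\,.
\end{equation}

\noindent
{\em The corrections.}
By Lemma \ref{lem:solve} we solve on $O'$
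$$
[\cN_n,Y]=Z'-\Pi_KR_n\,,\qquad\cN_nk+\hat\zeta\cdot\Pi_K\tilde E=\Pi_Kg\,,
$$
and we put $h:=\cV_n\Phi_nk$. The function $\Phi_nk$ has range $4K$. So \eqref{low} and (R2) yield
\begin{equation}\label{corr}
[\![Y]\!]+|Z'|_0\le N^{C-\tc}\,,\qquad\|k\|_\mu+|\hat\zeta|_0\le N^{C-2\tc}\,,\qquad\|h\|_s\lesssim_sK^sN^{C-2\tc}\,.
\end{equation}
Let $\chi_n(\om)$ be a smooth function supported in $O'$, equal to $1$ on $O_{n+1}$, with $|\chi_n|_0\lesssim\delta_n^{-r}$. We define
$$
U_{n+1}:=U_n+\chi_n\Pi_{N_{n+1}}h^{\rm re}\,,\quad\zeta_{n+1}:=\zeta_n+\chi_n{\rm Re}\,\hat\zeta\,,\quad Y_n:=\chi_nY\,,\quad Z_{n+1}:=Z_n+\chi_nZ'\,,
$$
and $\Phi_{n+1}:=\Phi_n(\Id+Y_n)$. These definitions do not depend on $\tc$. Properties (S1) and (S2) hold at step $n+1$, because $N+6K\le N_{n+1}$. The bounds on the increments in (S4) follow from \eqref{corr}.

\smallskip\noindent
{\em The new errors.}
We work on $O_{n+1}$, where $\chi_n=1$. Let $L$ be the linearized operator at $U_n$. By \eqref{conj} and \eqref{Rn},
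$$
F_n+Lh+\hat\zeta\cdot E=\cW_n\Phi_n\Big(R_nk-\Pi_K^\bot(g-\hat\zeta\cdot\tilde E)\Big)+\cE_n\Phi_nk\,.
$$
By (R2), \eqref{low} and \eqref{corr}, the term with $R_nk$ is bounded by $N^{C-3\tc}$. The term with $\Pi_K^\bot$ is $O(N^{-\infty})$, and by (R3) so is the last one. Since $N_{n+1}=K^{8/7}$, \eqref{corr} shows that $\|\Pi^\bot_{N_{n+1}}h\|_\mu=O(N^{-\infty})$. Taking real parts and using (R5), we get $\|F_{n+1}\|_0\le N^{C-3\tc}$.

The equation for $Y$ gives
$$
(\cN_n+R_n)(\Id+Y)=(\Id+Y)(\cN_n+Z')+\Pi_K^\bot R_n+R_nY-YZ'\,.
$$
Therefore
\begin{align*}
R_{n+1}={}&(\Id+Y)^{-1}\big(\Pi_K^\bot R_n+R_nY-YZ'\big)\\
&+\Phi_{n+1}^{-1}\Big([\cD_{n+1}-\cD_n,\Phi_{n+1}]+\big(R(U_{n+1})-R(U_n)\big)\Phi_{n+1}\Big)\,.
\end{align*}
By \eqref{low} and \eqref{corr}, the first line is bounded by $N^{C-2\tc}$. By (R1) and $|\Phi_{n+1}|_1\lesssim1$, so is the second.

Let $\tb$ be the largest of the exponents $C$ which have occurred. Since $\tc\ge10\tb$, we conclude that
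$$
\epsilon_{n+1}\le N^{\tb-3\tc/2}\le N^{-7\tc/5}=N_{n+1}^{-21\tc/20}\,.
$$
With $\tc=\ta$ this gives (S3) at step $n+1$.
\end{proof}

\subsection{The invariant torus}\label{sec:limit}

Let $G_\infty:=\bigcap_nG_n$. By (S3),
\begin{equation}\label{measG}
{\rm meas}(G_0\setminus G_\infty)\lesssim K_0^{-1}\to0\qquad\text{as }\e\to0\,.
\end{equation}
By (S4), if $\epsilon_n\le N_n^{-\tc}$ for all large $n$, then the same is true with $\frac{21}{20}\tc$ in place of $\tc$. Hence it is true for every $\tc$. So the increments in (S4) decay faster than any power of $N_n$, and by (S1) this holds in every norm. Consequently $U_n$, $\zeta_n$, $\Phi_n$, $Z_n$ converge in every norm to limits $U$, $\zeta$, $\Phi$, $Z$. In particular $U$ is ${\cal C}^\infty$-smooth.

For the numbers $s$ and $\varsigma$ of Theorem \ref{thm:main}, (S4) gives
$$
\|U-U_0\|_s\lesssim_s\sum_nN_n^{7s/6+\tb-2\ta}\,,\qquad N_0^{2\ta+1}=|\e|^{-1}\,.
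$$
Choosing $\ta$ large enough, we obtain (K2) for small $\e$. For $\om\in G_\infty$ we have $F(U,\zeta)=0$, hence $\zeta=0$ by Lemma \ref{lem:zeta}. Since $U$ is ${\cal C}^1$-close to the embedding $U_0$, this proves (K1).

For $\om\in G_\infty$ we also have $\cE=0$ and $R_n\to0$. So the operators associated to $U$ satisfy
\begin{equation}\label{reduced}
L\,\cV\Phi=\cW\Phi\,\cN\,,\qquad\cN=\cD+D+Z\,.
\end{equation}
The blocks are now $B_0$ and all the pairs with $j_B>J$, and $\cN$ has the form \eqref{blocks}. For $(\ell,B)\ne(0,B_0)$, the triple $(\ell,B,*)$ is admissible at all late steps. By \eqref{melnikov} and the rapid convergence of the data,
\begin{equation}\label{first}
\ii\lambda\,\om\cdot\ell+A_B\quad\text{is invertible for all }(\ell,B)\ne(0,B_0)\,.
\end{equation}

\subsection{Linear stability}\label{sec:stab}

Our transformations were not required to be symplectic, so the stability of the blocks $A_B$ has still to be proved. We deduce it from the conservation of $\Lambda$ and $\mathfrak h$. Fix $\om\in G_\infty$ and $\ph\in\T^S$, and put
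$$
t':=t+\vartheta(\ph+\om t)\,,\qquad W(\ph):=\cC_1(\ph)\,(\cC_2Q\Phi)(\ph+\om\vartheta(\ph))\,.
$$
The difference $t'-t$ is bounded, and $W^{\pm1}$ are uniformly bounded on each $H^n$. By \eqref{reduced} and (R4), $h(t)=W(\ph+\om t)k(t')$ solves the linearized equation if and only if
\begin{equation}\label{keq}
\lambda\,\frac{dk}{dt'}+\big(m\pa_x+D+Z(\ph+\om t')\big)k=0\,.
\end{equation}
This system leaves the span of each block invariant. The linearized equation preserves $\Lambda$ and $\mathfrak h$, and so do $\cC_1$, $\cC_2$ and $Q$. Therefore, for solutions $k,k'$ of \eqref{keq},
\begin{equation}\label{conserved}
\Lambda(\Phi k,\Phi k')\quad\text{and}\quad\mathfrak h(\Phi k)\quad\text{are constant}\,,\qquad\Phi=\Phi(\ph+\om t')\,.
\end{equation}

\noindent
{\bf Elliptic directions:}
Consider an invariant subspace of \eqref{keq} on which $|\mathfrak h(k)|\ge\frac34\|k\|_{L^2}^2$. Since $\Phi$ is close to the identity, $|\mathfrak h(\Phi k)|$ lies between $\frac12\|k\|_{L^2}^2$ and $2\|k\|_{L^2}^2$ there. By \eqref{conserved}, the norm of a solution in this subspace changes at most by a factor two. This applies to every pair, because its two indices have the same sign $\sigma$.

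On the low block, \eqref{keq} reads $\lambda\dot k+A_{B_0}k=0$. For the unperturbed data, the spectrum of $A_{B_0}$ consists of the three groups $\{0\}$, $\{\ii\Omega_j\}$ and $\{-\ii\Omega_j\}$, with $|j|\le J$, $j\notin S$. By \eqref{G0} their mutual distances are at least $\gamma$. So the span of $B_0$ splits into invariant subspaces $\mathsf E^0\oplus\mathsf E^+\oplus\mathsf E^-$. They are close to the coordinate subspaces given by $j\in S$, and by $j\notin S$ with $\sigma=\pm$. The preceding argument applies to $\mathsf E^\pm$.

\medskip\noindent
{\bf Tangential directions:}
Differentiating the equation for $U$ gives $L\,\pa_{\ph_j}U=0$. So $y_j:=(\cV\Phi)^{-1}\pa_{\ph_j}U$ satisfies $\cN y_j=0$. By \eqref{first}, the $y_j$ are constant vectors in $\ker A_{B_0}\subset\mathsf E^0$. They are linearly independent because $U$ is an embedding.

The function $\Lambda(\pa_{\ph_i}U,\pa_{\ph_j}U)$ is invariant under the linear flow on $\T^S$, hence constant. It has zero average by the proof of Lemma \ref{lem:zeta}, so it vanishes. Consider on $\mathsf E^0$ the form
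$$
\bar\Lambda(k,k'):=\langle\Lambda(\Phi k,\Phi k')\rangle\,.
$$
It is nondegenerate, being close to the restriction of $\Lambda$ to the modes $j\in S$. We have just seen that $\bar\Lambda(y_i,y_j)=0$. As $\dim\mathsf E^0=2d$, the span of the $y_j$ is Lagrangian.

Averaging \eqref{conserved} over $\ph$ and differentiating in $t'$, we find $\bar\Lambda(A_{B_0}k,k')=-\bar\Lambda(k,A_{B_0}k')$. Taking $k'=y_j$ shows that $A_{B_0}$ maps $\mathsf E^0$ into the span of the $y_j$. Hence $A_{B_0}^2=0$ on $\mathsf E^0$, and the solutions there are
$$
k(t')=k(0)-\lambda^{-1}t'A_{B_0}k(0)\,,\qquad A_{B_0}k(0)\in{\rm span}\{y_j\}\,.
$$
Finally, $W(\ph)y_j=\pa_{\ph_j}U(\ph)$. Summing over the blocks and taking real parts, we obtain (K3).

\subsection{Summary of the proof of Theorem \ref{thm:main}}

Let $\delta>0$. By Lemma \ref{lem:nondeg}$(i)$, up to a set of measure less than $\delta$, $\Xi$ is covered by finitely many sets $\xi(\cO)$, with $\cO$ a ball as in Section \ref{sec:Q}. By \eqref{measG0} we can fix $\gamma$ so that the sets $\xi(\cO\setminus G_0)$ have total measure less than $\delta$. By \eqref{measG}, the same is true of the sets $\xi(G_0\setminus G_\infty)$ when $\e$ is small enough.

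Subsections \ref{sec:limit} and \ref{sec:stab} establish (K1)--(K3) for all $\xi$ in the union of the compact sets $\xi(G_\infty)$. This union covers $\Xi$ up to measure $3\delta$. Letting $\delta$ tend to zero sufficiently slowly as $\e\to0$, we obtain the sets $\Xi_\e$. \hfill$\square$

\section{Appendix A: a measure estimate for determinants}

We use the following classical fact, see e.g.\ \cite[Theorem 17.1]{R}. If a real function $g\in{\cal C}^n$ satisfies $|g^{(n)}|\ge c>0$ on an interval, then the set where $|g|\le\eta$ has measure at most $C_n(\eta/c)^{1/n}$.

\begin{lemma}\label{lem:det}
For any $C_2>0$ there are $\theta,C>0$, depending only on $C_2$, $r$ and $\cO$, with the following property. Let $\ell\in\Z^S\setminus\{0\}$, and let $\sM(\om)=\ii\,\om\cdot\ell+\sD+\sA(\om)$ be an $n\times n$ matrix with $n\le r$. Assume that $\sD$ is constant and that
$$
\|\sD\|\le C_2|\ell|\,,\qquad\|\sA\|_{{\cal C}^r(\cO)}\le\theta|\ell|\,.
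$$
Then for any $0<\eta<1$ one has $\|\sM^{-1}\|\le C/\eta$ outside an open subset of $\cO$ of measure at most $C\eta^{1/r}$.
\end{lemma}
\begin{proof}
Let $P:=\det(\sM/|\ell|)$, and let $P_0$ be the same determinant for $\sA=0$. Then $\|P-P_0\|_{{\cal C}^r(\cO)}\le C\theta$. Choose $k\in S$ with $|\ell_k|\ge|\ell|/d$. Since
$$
\pa_{\om_k}^nP_0=n!\,\big(\ii\ell_k/|\ell|\big)^n\,,
$$
we have $|\pa^n_{\om_k}{\rm Re}(\ii^{-n}P)|\ge d^{-r}/2$ on $\cO$ if $\theta$ is small. Every line parallel to the $k$-th axis meets the ball $\cO$ in an interval. By the fact recalled above and Fubini's theorem, the open set $\{|P|<\eta\}$ has measure at most $C\eta^{1/r}$. On its complement the bound on $\sM^{-1}$ follows from Cramer's rule, since $\sM/|\ell|$ is bounded.
\end{proof}

\end{document}
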